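\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Circumscribing symmetric convex bodies with parallelotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a normed space, a parallelotope that circumscribes the unit ball
circumscribes a translate of every body of constant width 2. We prove that in
all sufficiently high dimensions, the smallest such parallelotope is largest,
relative to the ball, exactly when the space is Euclidean. This solves an
extremal problem that goes back to Dvoretzky and Rogers. The regular hexagon
and the rhombic dodecahedron make the statement false in dimensions 2 and 3. We
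also solve two problems of Busemann and Petty in high dimensions.
\end{abstract}

\maketitle

Let $K$ be the unit ball of a norm on $\R^n$. A parallelotope circumscribed
about $K$ contains a translate of every set of diameter 2 in that norm, and it
circumscribes a translate of every body of constant width 2. So every normed
space has universal covers of this simple kind, and one would like to know how
small they can be made. Write $|K|$ for volume, $B$ for the Euclidean unit
ball, and $\kappa_n=|B|$. The best parallelotope around $B$ is a cube of volume
$2^n$. We will prove that in high dimensions no other norm is as bad.

\begin{theorem}\label{th:main}
For all sufficiently large $n$, every centrally symmetric convex body
$K\subset\R^n$ is contained in a parallelotope of volume at most
$$2^n|K|/\kappa_n .$$
The inequality is strict unless $K$ is an ellipsoid. In every dimension, the
same bound holds up to an absolute constant factor.
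\end{theorem}

The problem goes back to Dvoretzky and Rogers \cite{DR}, whose lemma gives this
bound with an extra factor of $(n^n/n!)^{1/2}$, roughly $e^{n/2}$. Their
estimate was refined in \cite{PS,FNZ}, but as far as we know the exponential
gap had remained. Euclidean universal covers have been studied both by
topological methods \cite{Kuperberg,HMS,Chen} and asymptotically \cite{ABPR}.

Some restriction on $n$ is necessary, and the polytope responsible is the one
in Kuperberg's paper \cite{Kuperberg}. The dual difference body $D_n$ of a
simplex is affinely equivalent to
$$\{x: |x_i|\le1,\ |x_i-x_j|\le 1\}.$$
This has volume $n+1$. Its facet normals are totally unimodular, so its
smallest parallelotope has volume $2^n$. Since $3<\pi$ and $4<4\pi/3$, the
hexagon $D_2$ and the rhombic dodecahedron $D_3$ both violate the bound.

We will choose the facets of the parallelotope one pair at a time. A single
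step is governed by the norm
$$N(u)=\frac{|K|/\kappa_n}{|K\cap u^\perp|/\kappa_{n-1}}\qquad(|u|=1),$$
extended homogeneously. It is convex by a theorem of Busemann \cite{Busemann},
so it is the support function of a convex body $I(K)$, the normalized
isoperimetrix.

\begin{theorem}\label{th:iso}
Let $n$ be sufficiently large and let $K\subset\R^n$ be an origin-symmetric
convex body which is not an ellipsoid. Then:
\begin{enumerate}
\item[(a)] $|I(K)|>|K|$.
\item[(b)] The Busemann area of $\partial K$, in the norm of $K$, exceeds the
Euclidean value $n\kappa_n$.
\item[(c)] The product of $|K\cap u^\perp|$ and the width of $K$ in the
direction $u$ is not constant.
\end{enumerate}
\end{theorem}

Parts (b) and (c) answer, in high dimensions, two questions of Busemann and
Petty \cite{BP}. Part (c) is their fifth problem, which Alfonseca, Nazarov,
Ryabogin, and Yaskin \cite{ANRY} solved for bodies close to a ball. Like them
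and the authors of \cite{FNRZ}, we use the fact that the Radon transform damps
spherical harmonics of degree 4 and higher. What lets us use it far from the
ball is the concentration of measure in convex bodies.

By Theorem~\ref{th:iso}(a), no step in a high dimension loses anything, while
the last few steps lose a bounded amount. To recover that amount, we show that
in dimension $n$ either the first step gains a factor of $e^{\eta/n}$, or $K$
is so nearly an ellipsoid that nothing is lost at the end. Theorem~\ref{th:main}
then follows because the harmonic series diverges.

\section{Support functions and sections}

All bodies are convex and symmetric about the origin. Let $h$ and $r$ be the
support function and the radial function of $K$, and let $K^\circ$ be its polar
body. The smallest parallelotope that contains $K$ has volume $2^n/P(K)$, where
$$P(K)=\max\{|\det(y_1,\ldots,y_n)|: y_i\in K^\circ\}.$$
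Put
$$\Phi(K)=\log\frac{P(K)|K|}{\kappa_n},\qquad v(K)=\log\frac{|K|}{|J|},$$
where $J$ is the largest ellipsoid in $K$. Our goal is $\Phi(K)\ge0$. Equality
holds for ellipsoids by Hadamard's inequality. The quantities $\Phi$, $v$, and
$|I(K)|/|K|$ are linearly invariant, and so is $N/h$ as a function of the
hyperplane $u^\perp$.

\begin{lemma}\label{l:step}
For every unit vector $u$,
$$\Phi(K)\ge\log\frac{N(u)}{h(u)}+\Phi(K\cap u^\perp).$$
If $N(u)\ge h(u)$, then $v(K\cap u^\perp)\le v(K)$. Finally, some $u$ satisfies
$N(u)/h(u)\ge(|I(K)|/|K|)^{1/n}$.
\end{lemma}

\begin{proof}
Extend optimal functionals for $K\cap u^\perp$ to elements of $K^\circ$ by the
Hahn--Banach theorem, and adjoin $u/h(u)$. As in \cite{DR}, the resulting
matrix is block triangular, so $P(K)\ge P(K\cap u^\perp)/h(u)$. This is the
first claim.

For the second claim we can assume that $J=B$. Then $N(u)\ge h(u)\ge1$. The
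section contains a unit ball, and its volume is $\kappa_{n-1}e^{v(K)}/N(u)$.

The third claim holds because $N\le\lambda h$ means that $I(K)\subset\lambda K$.
\end{proof}

The letters $C$ and $c$, and the symbols $\lesssim$ and $O(\cdot)$, refer to
absolute constants unless we say otherwise.

\begin{lemma}\label{l:close}
If $|K\triangle L|\le\eps|K|$ and $\eps\le c$, then
$|L\cap u^\perp|/|K\cap u^\perp|=1+O(\sqrt\eps)$ for all $u$.
\end{lemma}

\begin{proof}
The volumes of the sections parallel to $u^\perp$ form two even, log-concave
functions on $\R$. Let $F$ be the one that is larger at 0, and let $G$ be the
other. Scale so that $F(0)=1$, and let $V=\int F$. By log-concavity,
$F(t)\ge1-3|t|/V$, while $G(t)\le G(0)$. Hence
$\int|F-G|\gtrsim(1-G(0))^2V$. The left side is $O(\eps V)$.
\end{proof}

\section{Spherical harmonics}

Integrals and $L^p$ norms on the sphere refer to the uniform probability
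measure $\sigma$. Let $g_k$ be the component of degree $k$ of an even function
$g$. The Laplacian $\Delta$ multiplies it by $-\lambda_k=-k(n+k-2)$. The Radon
transform $R$, which averages over equators, multiplies it by
$$R_k=(-1)^{k/2}\frac{1\cdot3\cdots(k-1)}{(n-1)(n+1)\cdots(n+k-3)}.$$
(See \cite{Groemer}.) For $n\ge7$, the sequence $\lambda_k|R_k|$ decreases from
$k=4$ on, so
\begin{equation}\label{e:mult}
\lambda_2|R_2|\lesssim1,\qquad \lambda_k|R_k|\lesssim1/n\quad(k\ge4).
\end{equation}

Let $t=\langle\theta,\theta'\rangle$. The operator $R^2$ has the kernel
$c_n(1-t^2)^{-1/2}$, with $c_n\le1$. Its Taylor coefficients in $t^2$ are
positive and decreasing. Each $t^{2j}$ is a positive semidefinite kernel that
only involves degrees up to $2j$. Thus for $g\ge0$ and even $k$,
\begin{equation}\label{e:kernel}
\sum_{j\ge k}\|(Rg)_j\|_2^2\le\iint t^k(1-t^2)^{-1/2}g(\theta)g(\theta').
\end{equation}

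If $Y$ is a homogeneous harmonic polynomial of degree $k$, let $\partial^jY$ be
its tensor of $j$th derivatives in $\R^n$, with the Hilbert--Schmidt norm.
Iterating the identity $\int|\partial Y|^2=k(n+2k-2)\int Y^2$ gives
\begin{equation}\label{e:deriv}
\int|\partial^jY|^2\le\bigl(k(n+2k)\bigr)^j\int Y^2 .
\end{equation}

Let $X$ be a uniformly random point of $K$. Call $K$ \emph{normalized} if
$|K|=\kappa_n$ and the covariance matrix of $X$ is a scalar. Every body has a
normalized linear image. We need four known facts; see \cite{BGVV} for the
classical ones.
\begin{enumerate}
\item[(A)] For any body, let $\Lambda$ be $\log n$ times the largest eigenvalue
of the covariance matrix. Then
$\operatorname{Var}g(X)\lesssim\Lambda\,\E|\partial g(X)|^2$
(Klartag \cite{Klartag}). Consequently (Gromov and Milman), if
$\Prob(X\in E)\ge1/5$, then
$\Prob(\operatorname{dist}(X,E)\ge\tau)\lesssim\exp(-c\tau/\sqrt\Lambda)$.
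\item[(B)] If $K$ is normalized, its covariance matrix is between $c/n$ and
$C/n$ (Klartag and Lehec \cite{KL}).
\item[(C)] If $K$ is normalized, then $|X|\lesssim\sqrt n$, and
$(\E|\langle X,e\rangle|^p)^{1/p}\lesssim p/\sqrt n$ for unit vectors $e$
(Borell). Also $\E\,Y(X)^4\lesssim(\E\,Y(X)^2)^2$ for quadratic polynomials $Y$
(Bourgain).
\item[(D)] For an even, log-concave probability density on $\R$, the value at 0
times the standard deviation is between $c$ and $C$ (Hensley).
\end{enumerate}

For the rest of this section, $K$ is normalized and $n$ is large. Put
$$a=r^{n-1},\qquad s=Ra,\qquad \bar s=\int a .$$
Then $N=1/s$ on the sphere, and $c\le s\le C$ by (B) and (D). In polar
coordinates,
\begin{equation}\label{e:polar}
\int ag=\frac{n-1}{n}\,\E\,\frac{g(X/|X|)}{|X|}.
\end{equation}
So the right side of \eqref{e:kernel} can be estimated with two independent
points $X$ and $X'$, in the spirit of Diaconis and Freedman \cite{DF}. Now $t$
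is the cosine of the angle between them. If $X^\perp$ is the component of $X$
orthogonal to $X'$, then $1-t^2=|X^\perp|^2/|X|^2$. Comparing volumes,
\begin{equation}\label{e:small}
\Prob(|X|\le\rho)\le\rho^n,\qquad
\Prob(|X^\perp|\le\rho)\le Cn\rho^{n-1}\le(2\rho)^{n-1}.
\end{equation}
Together with (C), this shows that each fixed moment of $|X|^{-1}$ and of
$(1-t^2)^{-1}$ is bounded, and that
\begin{equation}\label{e:moment}
(\E|t|^p)^{1/p}\lesssim p/\sqrt n\qquad(1\le p\le n/4).
\end{equation}

We measure the distance from $K$ to $B$ in three ways:
$$D=\int(r^{n/2}-1)^2=2-2\int r^{n/2},\qquad H=n(1-\bar s),\qquad
Q=\sum_k\lambda_k^2\|s_k\|_2^2 .$$
The function $p\mapsto\int r^{np}$ is convex and equals 1 at $p=1$, so
$H\ge D$. By the Cauchy--Schwarz inequality,
$|K\triangle B|\le2\sqrt D\,\kappa_n$.

\begin{proposition}\label{p:Q}
For large $n$, we have $Q\lesssim(\log n)^2/n$ and $Q\le n^{-1/4}D$.
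\end{proposition}

\begin{proof}
Let $S$ be a symmetric subset of the sphere, let $g=a1_S$, and let
$q=\Prob(X/|X|\in S)$. For $m=4$ or $6$, we sum \eqref{e:kernel} using
$\lambda_k\le nk^2$, and then apply H\"older's inequality and \eqref{e:moment}:
\begin{equation}\label{e:tail}
\sum_{k\ge m}\lambda_k^2\|(Rg)_k\|_2^2
\lesssim n^2\iint t^m(1-t^2)^{-11/2}g(\theta)g(\theta')
\lesssim n^{2-m/2}q^{3/2}.
\end{equation}
Taking $S$ to be the whole sphere, the degrees $k\ge6$ contribute $O(1/n)$ to
$Q$.

Let $Y$ be a harmonic quadratic with $\|Y\|_2=1$. Then $\E\,Y(X)=0$ because $K$
is normalized, and $\E\,Y(X)^2\lesssim\log n$ by (A), (B), and \eqref{e:deriv}.
Also $\operatorname{Var}|X|^{-3}\lesssim(\log n)/n$ by (A). Hence
$$\Bigl|\int aY\Bigr|\le\bigl|\E\,Y(X)|X|^{-3}\bigr|\lesssim(\log n)/\sqrt n .$$

Next let $Y$ be a harmonic quartic with $\|Y\|_2=1$. Then
$|\partial^4Y|^2\lesssim n^4$, so $\E|\partial^3Y(X)|^2\lesssim n^3$. The
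entries of $\partial^2Y(X)$ have mean zero because they are harmonic
quadratics, and those of $\partial Y(X)$ have mean zero because they are odd.
Two applications of (A) give $\E|\partial Y(X)|^2\lesssim n(\log n)^2$. Since
$4|Y(x)|\le|x||\partial Y(x)|$,
$$\Bigl|\int aY\Bigr|\le\E\,|Y(X)||X|^{-5}\lesssim\sqrt n\log n .$$
In view of \eqref{e:mult}, this proves the first bound.

For the second bound, let $S=\{r^n\ge2\}$, so that $q\lesssim D$. Then
$\|a-g-1\|_2^2\lesssim D$. By \eqref{e:mult} and \eqref{e:tail}, the degrees
$k\ge4$ contribute $O(D/n^2+D^{3/2})$ to $Q$. For a harmonic quadratic $Y$ as
above, $\int r^{n+2}Y=0$, so
$$\int aY=\int(r^{n-1}-r^{n+2})Y .$$
Off $S$ we have $|r^{n-1}-r^{n+2}|\lesssim|r^{n/2}-1|/n$, which contributes
$O(\sqrt D/n)$. By (C), the contribution of $S$ is at most
$$\int_Sr^{n+2}|Y|\lesssim\E\bigl[|Y(X)|;\,X/|X|\in S\bigr]
\lesssim D^{3/4}\sqrt{\log n}.$$
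Therefore $Q\lesssim D/n^2+D^{3/2}\log n$. Combine this with the first bound,
using $\min(1/n,D^{3/2})\le n^{-1/3}D$.
\end{proof}

\section{One step}

\begin{proposition}\label{p:iso}
There is an $n_0$ such that if $n\ge n_0$ and $K$ is normalized, then
$$\log\frac{|I(K)|}{|K|}\ge\frac H2 .$$
\end{proposition}

\begin{proof}
Both sides are continuous in $K$, so we can assume that $r$, and hence $N$, is
smooth. Let $\nabla$ be the covariant derivative on the sphere. Then
$$\frac{|I(K)|}{\kappa_n}=\int N^n\det(\Id+\nabla^2N/N),$$
and the integrand is non-negative because $N$ is a support function. Write
$s=\bar s(1+\phi)$ and
$$Z=n|\phi|+\sqrt n\,|\nabla\phi|+|\Delta\phi|+|\nabla^2\phi| .$$
The function $\phi$ is even and has mean zero. Using Bochner's formula for the
last term, $\int Z^2\lesssim\int(\Delta\phi)^2\lesssim Q$.

We claim that everywhere
\begin{equation}\label{e:point}
(\bar sN)^n\det(\Id+\nabla^2N/N)\ge1-n\phi-\Delta\phi-CZ^2 .
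\end{equation}
Where $Z\ge1/4$, the right side is negative if $C$ is large. Where $Z\le1/4$,
we use $(\bar sN)^n\ge e^{-n\phi}$ and the inequality of symmetric matrices
$$\nabla^2N/N\ge-\nabla^2\phi/(1+\phi).$$
Since $\log(1-x)\ge-x-x^2$ for $|x|\le1/2$, the determinant is at least
$\exp(-\Delta\phi-CZ^2)$. This proves the claim.

Integrating \eqref{e:point} gives
$$|I(K)|/\kappa_n\ge\bar s^{-n}(1-CQ)\ge e^H(1-CQ).$$
By Proposition~\ref{p:Q}, $Q$ tends to 0 as $n$ grows, and $Q\le n^{-1/4}H$.
\end{proof}

Since $H=0$ only when $K=B$, this proves Theorem~\ref{th:iso}(a). If $\nu$ is
the outer normal, the Busemann area of $\partial K$ is
$$\int_{\partial K}\frac{\kappa_{n-1}}{|K\cap\nu^\perp|}
=\frac{\kappa_n}{|K|}\int_{\partial K}N(\nu)
\ge n\kappa_n\Bigl(\frac{|I(K)|}{|K|}\Bigr)^{1/n}$$
by Minkowski's inequality. This proves part (b). We return to part (c) in
Section~\ref{s:odds}.

\section{Near an ellipsoid}

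Fix $d=\max(n_0,8)$. We first work near the ball in this one dimension, with an
$L^1$ argument similar to the one that Kallus \cite{Kallus} used for packing.
Lemma~\ref{l:step} then carries the result to all higher dimensions.

\begin{proposition}\label{p:local}
There is a $v_0>0$ such that if $n>d$ and $v(K)\le v_0$, then
$$\Phi(K)\ge\frac1n\log\frac{|I(K)|}{|K|}\ge0 .$$
\end{proposition}

\begin{proof}
By Lemma~\ref{l:step}, Proposition~\ref{p:iso}, and induction on $n$, it
suffices to find $v_0$ such that $v(K)\le v_0$ implies $\Phi(K)\ge0$ in
dimension $d$. Suppose instead that there is a sequence of bodies in $\R^d$
with $v(K)\to0$ and $\Phi(K)<0$. We can take them to be smooth. In this proof,
constants may depend on $d$.

Let $f=1/r$ be the norm of $K$. Choose a volume-preserving linear image that
minimizes $\int f$, and rescale so that $\int f=1$. The first variation shows
that $f_2=0$, so $\phi=f-1$ only has components of degree 4 and higher. Because
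$v(K)\to0$, and because the ball is in its minimizing position and no other
ellipsoid is, $\delta=\|\phi\|_\infty\to0$. Let $\eps=\|\phi\|_1$, which is not
zero. By Jensen's inequality $|K|\ge\kappa_d$, so $P(K)<1$.

We first bound $\nabla\phi$. Along a great circle, convexity gives
$\phi''\ge-2$. Hence
$$\phi\bigl(x+\phi'(x)/4\bigr)\ge\phi(x)+\tfrac3{16}\phi'(x)^2 .$$
The map $x\mapsto x+\phi'(x)/4$ of the circle has derivative at least $1/2$.
Integrating, and averaging over great circles, we obtain
$$|\nabla\phi|^2\lesssim\delta,\qquad\int|\nabla\phi|^2\lesssim\eps .$$

Let $\theta_1,\ldots,\theta_d$ be a uniformly random orthonormal frame. The
vectors
$$y_i=f(\theta_i)\theta_i+\nabla\phi(\theta_i)$$
are gradients of the norm, so they lie in $K^\circ$. Their matrix $M$ in the
frame therefore has $\det M<1$. Put
$W_{ij}=\langle\nabla\phi(\theta_i),\theta_j\rangle$. Up to an error whose mean
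absolute value is $O(\eps\sqrt\delta)$,
$$\det M-1=\sum_i\phi(\theta_i)-\sum_{i<j}W_{ij}W_{ji}.$$

Now condition on $\theta_1$. The first sum becomes $T\phi(\theta_1)$, where
$T=\Id+(d-1)R$. Differentiating $R\phi$ along a rotation shows that
$$\E[W_{1j}W_{j1}\mid\theta_1]=-\langle\nabla\phi,\nabla R\phi\rangle(\theta_1).$$
By \eqref{e:mult}, the $L^1$ norm of this function is
$O(\|\nabla\phi\|_2\|\phi\|_2)=O(\eps\sqrt\delta)$. The terms with $i,j\ne1$
obey the same bound: apply the same identity in the sphere orthogonal to
$\theta_1$, and then average over $\theta_1$. So $T\phi$ is within $o(\eps)$,
in $L^1$, of a negative function. It has mean zero, and thus
$\|T\phi\|_1=o(\eps)$.

On the other hand, $T$ multiplies each component of degree $k\ge4$ by at least
$1/2$. The kernel of $R^2$ is square-integrable, so
$$\|R^2\phi\|_2\le2\|R^2T\phi\|_2\lesssim\|T\phi\|_1 .$$
The identity
$$\phi=(\Id-(d-1)R)T\phi+(d-1)^2R^2\phi$$
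now gives $\eps\lesssim\|T\phi\|_1$, a contradiction.
\end{proof}

\section{Dents}

The bound $v(K)\le v_0$ asks that $K$ contain a ball of nearly its own volume.
A body can be close to $B$ in measure and still fail this test, because it has
dents. We will show that if the first step gains little, then the dents can be
filled at negligible cost. The reason is that a typical direction is far from
all of them. Let
$$\beta=n^{-0.49}.$$

\begin{lemma}\label{l:flat}
Let $K$ be normalized and let $n$ be large. For all $\theta$ in a set of
measure at least $0.98$, and for every unit vector $u$ with
$|u-\theta|\le2\beta$,
$$N(u)=1/\bar s+O(n^{-1.02}).$$
\end{lemma}

\begin{proof}
By (A) and (B), there is a constant $\ell$ such that
$\Prob(|X|>\ell)\le\exp(-n^{0.4})$. Let $\tilde s=R(\min(r,\ell)^{n-1})$ be the
section function of $K\cap\ell B$. By Lemma~\ref{l:close},
$\tilde s=s+O(n^{-3})$ everywhere. Let $A_k=\|\tilde s_k\|_2$.

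Proposition~\ref{p:Q} gives $A_2,A_4\lesssim n^{-3/2}\log n$. For even $k\ge6$,
\eqref{e:kernel} and H\"older's inequality give
$$\sum_{j\ge k}A_j^2\lesssim\E\bigl[t^{2k};\,|X|\le\ell\bigr]^{1/2}.$$
If $k\le n^{0.1}$, then $A_k\le(Ck/\sqrt n)^{k/2}$ by \eqref{e:moment}. For
any $k$, we can split according to whether $1-t^2\le\rho^2$ and use
\eqref{e:small}:
$$\sum_{j\ge k}A_j^2\lesssim\bigl(e^{-k\rho^2}+(C\rho)^{n-1}\bigr)^{1/2}.$$
A small constant $\rho$ gives $A_k\lesssim e^{-c\min(k,n)}$. The choice
$\rho=n^{-0.15}$ gives
\begin{equation}\label{e:high}
\sum_{j>n^{1.4}}A_j^2\le n^{-0.07n}.
\end{equation}

Consider first the degrees $2\le k\le n^{1.4}$. By Taylor's formula and
\eqref{e:deriv}, the function
$\theta\mapsto\sup_{|u-\theta|\le4\beta}|\tilde s_k(u)|$ has $L^2$ norm at most
$A_kF_k$, where
$$F_k=\sum_{j=0}^k\frac{\bigl(4\beta\sqrt{k(n+2k)}\bigr)^j}{j!}.$$
If $k\le n^{0.1}$, then $F_k\le(Cn^{0.01}\sqrt k)^k$, so that
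$A_kF_k\le(Ckn^{-0.24})^k$ for $k\ge6$. If $n^{0.1}\le k\le n^{1.4}$, then
$F_k=e^{o(\min(k,n))}$. Thus $\sum A_kF_k\lesssim n^{-1.4}$. For $\theta$
outside a set of measure $0.01$, these degrees contribute at most $n^{-1.3}$
throughout the cap $|u-\theta|\le4\beta$.

Let $\Omega$ be the set where the degrees above $n^{1.4}$ contribute more than
$n^{-2}$ in absolute value. By \eqref{e:high}, $\sigma(\Omega)\le n^{-0.06n}$.
For $\theta$ outside another set of measure $0.01$, the set $\Omega$ occupies
at most an $n^{-0.05n}$ fraction of the cap. On the rest of the cap,
$N=1/\bar s+O(n^{-1.3})$.

Convexity now removes the exceptional set. Let $|u-\theta|\le2\beta$. A cap of
radius $n^{-0.51}$ around $u$ is at least a $(cn^{-0.02})^n$ fraction of the
large cap. So there is a vector $z\perp u$, with $|z|\le n^{-0.51}$, such that
the directions of $u-z$, $u+z$, and $u+2z$ all avoid $\Omega$. At these three
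points $N=1/\bar s+O(n^{-1.02})$, and
$$2N(u+z)-N(u+2z)\le N(u)\le\tfrac12\bigl(N(u+z)+N(u-z)\bigr).\qedhere$$
\end{proof}

\begin{proposition}\label{p:fill}
There is an $\eta>0$ such that for large $n$, if $N\le e^{\eta/n}h$
everywhere, then $\Phi(K)\ge0$.
\end{proposition}

\begin{proof}
Fix a small $\eta\le v_0/3$, and let $K$ be normalized. The hypothesis says
that $K\supset e^{-\eta/n}I(K)$. By Proposition~\ref{p:iso}, $D\le H\le2\eta$,
so that
$$1\le1/\bar s\le1+3\eta/n .$$
Lemma~\ref{l:close}, applied to $K$ and $B$, gives $N=1+O(D^{1/4})$ on the
sphere. In particular $h\ge1/2$.

Let $\rho=1-2\eta/n$. If $D\le n^{-10}$, then $h\ge\rho$ everywhere. In this
case $v(K)\le3\eta$ and Proposition~\ref{p:local} applies. So we assume that
$D>n^{-10}$. Let $K'$ be the convex hull of $K$ and $\rho B$; its support
function is $\max(h,\rho)$. The main task is to show that
\begin{equation}\label{e:fill}
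|K'\setminus K|\le n^{-100}|K'| .
\end{equation}

Let $A$ be the set of $\theta$ that satisfy both Lemma~\ref{l:flat} and
$1/2\le r(\theta)^n\le2$. Since $D$ is small, $\sigma(A)\ge0.9$. Fix
$\theta\in A$, and consider a point
$$x=\tau(\theta+z)\in K',\qquad \tau\ge0,\quad z\perp\theta,\quad|z|\le\beta/20 .$$
We claim that $x\in K$. Note that $\beta^2$ is much larger than $1/n$.

Suppose first that $\tau\le1+\beta^2/20$. We check that
$\langle x,u\rangle\le h(u)$ for every unit vector $u$. If
$\langle u,\theta\rangle\le0$, then $\langle x,u\rangle\le\beta\le h(u)$.
Otherwise $u$ is a positive multiple of $\theta+w$ with $w\perp\theta$. If
$|w|\le\beta$, then $h(u)\ge\rho$ by Lemma~\ref{l:flat}. So $K$ and $K'$ have
the same supporting hyperplane in the direction $u$, and the inequality holds.
If $|w|>\beta$, then convexity and Lemma~\ref{l:flat} give
$$N(\theta+w)\ge N(\theta)
+\frac{|w|}\beta\Bigl(N\Bigl(\theta+\frac{\beta w}{|w|}\Bigr)-N(\theta)\Bigr)
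\ge1+\frac{\beta|w|}3 .$$
Hence
$$h(\theta+w)\ge1+\frac{\beta|w|}4
\ge\Bigl(1+\frac{\beta^2}{20}\Bigr)\Bigl(1+\frac{\beta|w|}{20}\Bigr)
\ge\langle x,\theta+w\rangle .$$

Larger values of $\tau$ do not occur. If one did, we could shrink $x$ until
$\tau=1+\beta^2/20$. The point $(1-\beta^2/100)\theta-\tau z$ lies in $\rho B$,
and its midpoint with $x$ is $(1+\beta^2/50)\theta$. This midpoint is in $K'$,
and hence in $K$ by the case just treated. That contradicts $r(\theta)^n\le2$,
and the claim is proved.

Let $E$ be the set of $x\in K$ with $|x|\ge1/2$ and $x/|x|\in A$. Then
$|E|\ge0.4\kappa_n$. By the claim, every point of $K'$ within $\beta/100$ of
$E$ is in $K$. Choose a body $L=K'\cap\lambda K$, with $\lambda\ge1$, such that
$|L|=\min(|K'|,2\kappa_n)$. Each one-dimensional marginal density of $L$ is at
least half that of $K$ at the origin. By (B) and (D), the covariance matrix of
$L$ is $O(1/n)$. By (A),
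$$|L\setminus K|\lesssim\exp\bigl(-c\beta\sqrt{n/\log n}\bigr)|L| .$$
This forces $L=K'$, and \eqref{e:fill} follows.

Since $K'\supset\rho B$, we now have $v(K')\le3\eta\le v_0$. By \eqref{e:fill}
and Lemma~\ref{l:close}, $I(K')\supset(1-Cn^{-50})I(K)$.
Propositions~\ref{p:local} and~\ref{p:iso} then give
$$\Phi(K')\ge\frac1n\Bigl(\frac H2-n^{-40}\Bigr)\ge n^{-12}.$$
Finally $P(K)\ge P(K')$, because $K\subset K'$. Therefore
$$\Phi(K)\ge\Phi(K')-\log(|K'|/|K|)>0 .\qedhere$$
\end{proof}

\section{High dimensions}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $m_n$ be the infimum of $\Phi$ in dimension $n$. It is finite by John's
theorem. Let $n$ be large and let $K\subset\R^n$. Either
Proposition~\ref{p:fill} applies and $\Phi(K)\ge0$, or some direction $u$ has
$N(u)>e^{\eta/n}h(u)$. In the second case, Lemma~\ref{l:step} gives
$\Phi(K)\ge m_{n-1}+\eta/n$. Thus
$$m_n\ge\min\bigl(0,\ m_{n-1}+\eta/n\bigr).$$
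Since $\sum1/n$ diverges, $m_n\ge0$ for all large $n$. In particular, $m_n$ is
bounded below over all dimensions.

If $m_{n-1}\ge0$ and $K$ is not an ellipsoid, then Lemma~\ref{l:step} and
Theorem~\ref{th:iso}(a) give
$$\Phi(K)\ge\frac1n\log\frac{|I(K)|}{|K|}>0 .\qedhere$$
\end{proof}

\section{Odds and ends}\label{s:odds}

We still owe the proof of Theorem~\ref{th:iso}(c). Let $K$ be normalized, and
let $\tilde I$ be the dilate of $I=I(K)$ with volume $\kappa_n$. We claim that
\begin{equation}\label{e:contract}
D(\tilde I)\lesssim n^{-1/4}D(K).
\end{equation}
By continuity we can assume that $K$ is smooth. We keep the notation of
Proposition~\ref{p:iso}. If $r_I$ is the radial function of $I$, then
parametrizing $\partial I$ by its normals gives
$$\int r_I^{n/2}=\int N^{n/2}\det(\Id+\nabla^2N/N)
\bigl(1+|\nabla N|^2/N^2\bigr)^{-n/4}.$$
The proof of \eqref{e:point} shows that the integrand is at least
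$\bar s^{-n/2}(1-n\phi/2-\Delta\phi-CZ^2)$. So the integral is at least
$\bar s^{-n/2}(1-CQ)$. In the other direction, Urysohn's inequality and the
bound $1+\phi\ge c$ give
$$\frac{|I|}{\kappa_n}\le\Bigl(\int N\Bigr)^n
\le\bar s^{-n}\Bigl(1+C\int\phi^2\Bigr)^n\le\bar s^{-n}(1+CQ).$$
Hence $D(\tilde I)\lesssim Q$, and Proposition~\ref{p:Q} yields
\eqref{e:contract}. If the product in part (c) is constant, then $N$ is
proportional to $h$, so $\tilde I=K$. For large $n$, \eqref{e:contract} then
forces $D(K)=0$, so $K$ is a ball.

Theorem~\ref{th:iso}(b) fails in low dimensions because of the same two
polytopes as before. The hexagon has perimeter $6<2\pi$ in its own norm. Each
of the twelve faces of the rhombic dodecahedron has one third of the area of
the parallel central section, so its Busemann area is $4\pi$, a tie with the
sphere.

Our argument gives no useful estimate of the dimension in which
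Theorem~\ref{th:main} begins to hold. The polytope $D_n$ stops being a
counterexample at $n=4$, although only narrowly, since $5>\pi^2/2$. We know of
no other counterexample in dimension 4 or higher, and it would be interesting
to decide whether $D_3$ is the last.

\end{document}
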